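\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\def\dist{\mathop{\rm dist}\nolimits}
\def\Im{\mathop{\rm Im}\nolimits}
\def\Re{\mathop{\rm Re}\nolimits}
\def\tr{\mathop{\rm tr}\nolimits}
\def\R{\mathbf{R}}
\def\T{\mathbf{T}}
\def\E{\mathbf{E}}
\def\P{\mathbf{P}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cT{\mathcal{T}}
\def\sM{\mathsf{M}}
\def\sN{\mathsf{N}}
\def\sR{\mathsf{R}}
\def\av#1{[\![#1]\!]}

\begin{document}
\begin{center}
{\large\bf Absolutely continuous spectrum for the Poisson point interactions on $\R^3$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
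\end{center}

\begin{abstract}
We prove that the Schr\"odinger operator on $\R^3$ with point interactions on a Poisson configuration almost surely has absolutely continuous spectrum. This holds for every density and every distribution of the interaction parameters, including the case of identical obstacles. The essential support of the absolutely continuous spectrum contains all high energies outside a set of finite measure. If the parameters are non-positive, it contains a whole half-line. The proof replaces an absorbing potential by the obstacles step by step, following the strategy recently introduced by OpenAI for the weakly disordered lattice Anderson model. Here the obstacles are not weak, and they can be arbitrarily close to each other.
\end{abstract}

\section{Introduction}

Given a locally finite set $Y\subset\R^3$ and real numbers $\alpha=(\alpha_y)_{y\in Y}$, the operator $-\Delta_{\alpha,Y}$ acts as $-\Delta$ on $\R^3\setminus Y$. Its domain consists of those $u\in L^2(\R^3)\cap H^2_{\rm loc}(\R^3\setminus Y)$ for which this Laplacian is square integrable and
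\[
u(x)=c_y\Big(\frac1{4\pi|x-y|}+\alpha_y\Big)+o(1)\qquad(x\to y\in Y)
\]
with some constants $c_y$, called the charges of $u$. We refer to \cite{AGHH} for the general theory. We study the following model of an amorphous medium.

\begin{assumption}\label{ass}
The set $Y$ is a Poisson configuration with intensity $\rho\,dx$, $\rho>0$. The $\alpha_y$ are independent marks with a common distribution $\nu$ on $\R$.
\end{assumption}

We write $H=-\Delta_{\alpha,Y}$. Kaminaga, Mine and Nakano established the basic properties of this operator.

\begin{theorem}[\cite{KMN1,KMN2}]\label{known}
Almost surely, $H$ is self-adjoint and $\sigma(H)=\R$. The expected number of eigenvalues in $(-\infty,E]$ of the Dirichlet or Neumann restriction of $H$ to $(0,L)^3$, divided by $L^3$, converges as $L\to\infty$. The two limits have the same right-continuous version $N(E)$, the integrated density of states (IDS).
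\end{theorem}

In \cite{KMN2} they also found the asymptotics of $N$ at $-\infty$. These results leave the spectral type open. Localization at low energies is known for point interactions on a lattice \cite{BG,HKK} and for Poisson potentials \cite{GHK}. At high energy or low density one expects extended states. For continuum models with regular potentials, the kinetic and diffusive limits in \cite{EE,ESY} support this, but they concern finite times. Absolutely continuous spectrum for the Anderson model on $\mathbf Z^d$, $d\ge3$, with weak uniformly distributed disorder was obtained only recently, in a preprint of OpenAI \cite{O1}. Yang and Yin \cite{YY} explain that method, prove finite-volume delocalization for more general weak disorder, and survey related work. We are not aware of a corresponding result for Poisson distributed obstacles in $\R^3$.

We say that $H$ has \textit{absolutely continuous spectrum throughout} $S$ if its absolutely continuous part has a non-zero spectral projection on every Borel subset of $S$ of positive Lebesgue measure. We call $E>0$ \textit{regular} if
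\begin{equation}\label{regular}
N(E+\zeta E)-N(E-\zeta E)\le E^{3/2}\zeta^{1/2}
\quad\mbox{for }0<\zeta\le\exp\big(-\log^2(\rho E^{-3/2})\big).
\end{equation}

\begin{theorem}\label{main}
For every $a>0$ there is $\rho_*>0$ with the following property. Under Assumption \ref{ass}, almost surely $H$ has absolutely continuous spectrum throughout the set of regular $E$ such that
\[
\rho\le\rho_*E^{3/2},\qquad \nu([-a\sqrt E,a\sqrt E])\ge1/2 .
\]
\end{theorem}

The theorem covers both high energy and low density. By Proposition \ref{ids}, very few energies are irregular, and we obtain the following.

\begin{corollary}
Let $\rho$ and $\nu$ be arbitrary. There are $E_0>0$ and a deterministic set $\mathcal E$ such that almost surely $H$ has absolutely continuous spectrum throughout $[E_0,\infty)\setminus\mathcal E$, and
\[
|\mathcal E\cap[E,\infty)|=O(E^{-n})\quad(E\to\infty)\qquad\mbox{for every }n .
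\]
If $\nu$ is supported in $(-\infty,0]$, one can take $\mathcal E=\emptyset$, so that $[E_0,\infty)\subset\sigma_{\rm ac}(H)$.
\end{corollary}

We do not prove that singular spectrum is absent at these energies. The set $\mathcal E$ is presumably unnecessary for every $\nu$.

Let us explain the mechanism. An obstacle added at $y$ changes the Green function $G(x,x')$ by $t\,G(x,y)G(y,x')$, where $t$ is a scattering amplitude. We represent the obstacles that have not yet been inserted, of density $p$, by the absorbing potential $p\,\E[t]$. As they are inserted and the potential is withdrawn, $G$ is approximately a martingale. The variance gained while $p$ is halved is of order $p\int|G(x,y)|^4dy$, with the singularity cut off. In three dimensions a Sobolev inequality makes this quantity decay as a power of $p$. Hence $\Im G(x,x)$ stays positive as $p\to0$.

The architecture of the proof is that of \cite{O1}. From there we take the gradual removal of a self-consistent damping, the three quantities in (A3)--(A5) below, the use of auxiliary randomness where an estimate fails, the later repair of such places by first spreading out the waves they emit, and the final rank comparison. Related quantities occur in \cite{BDH}. Our treatment of the Dirichlet form is close to the energy identity in \cite{O2} and to the martingale argument in \cite{KS}. No result of these four papers is used.

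The new difficulties are that each obstacle changes $G$ nearby by an amount of order one, that close obstacles can resonate, and that there may be no continuous coupling constant to average over. They are handled by the decomposition in Proposition \ref{leaders}, the uniform bound for clusters in Lemma \ref{cluster}, the zones in section \ref{s-trials}, and a determinant argument combined with the IDS in section \ref{s-defects}.

Sections 2 and 3 contain preliminaries. In section 4 we reduce Theorem \ref{main} to Lemma \ref{key}, which is proved in sections 5 and 6. Section 7 collects auxiliary results that are independent of the rest. We write $a\lesssim b$ for $a\le Cb$, and $\langle x\rangle=1+|x|$.

\section{Damped operators with finitely many point interactions}

Let $\T=(\R/L\mathbf Z)^3$ with $L\in\mathbf N$. A \textit{state} consists of
\begin{itemize}
\item a finite set $X\subset\T$ of obstacles with real parameters, defining a self-adjoint operator $H_X$;
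\item a non-empty union $A$ of closed unit lattice cubes, the \textit{active set}, with $\dist(X,A)\ge10$;
\item a bounded function $V$ that vanishes off $A$, with $w:=\Im V>0$ on $A$.
\end{itemize}
A null vector of $H_X-1-V$ vanishes on $A$, hence everywhere by unique continuation. Since $H_X$ has compact resolvent, $G=(H_X-1-V)^{-1}$ exists. Its kernel is symmetric. On the diagonal, $G(x,x)$ means the limit of $G(x,x')-(4\pi|x-x'|)^{-1}$. Put
\[
G_x=G(\cdot,x),\quad s(x)=\Im G(x,x),\quad \|\psi\|_w^2=\int w|\psi|^2,\quad G_0(x)=\frac{e^{i|x|}}{4\pi|x|}.
\]
The identity $G-G^*=2iG^*wG$ gives
\begin{equation}\label{ward}
\Im G(x,x')=\int w\,\overline{G_x}G_{x'},\qquad s(x)=\|G_x\|_w^2,\qquad\|w^{1/2}Gw^{1/2}\|\le1 .
\end{equation}

A variation of $V$ gives $dG=G\,(dV)\,G$. A new obstacle at $y$ with parameter $\alpha$ adds $t\,G_y\otimes G_y$ to $G$, where $t=(\alpha-G(y,y))^{-1}$. More generally, suppose that $k$ obstacles are added or removed. By Krein's formula the new Green function is
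\begin{equation}\label{krein}
G'(x,x')=G(x,x')+\Psi(x)\xi_{x'},\qquad(\mathsf B-i\sM)\xi_{x'}=\Psi(x')^T .
\end{equation}
The entries of the row vector $\Psi(x)$ are the values of $G_x$ at the added points and its charges at the removed points. The matrices $\mathsf B$ and $\sM$ are real symmetric, and $(\xi,\sM\xi)=\|\Psi\xi\|_w^2$. The entries of $\Psi$ obey \eqref{ward} and the variation formulas just as the functions $G_x$ do, with $\sM$ in the role of $\Im G$.

\begin{definition}
A finite family of closed balls is \textit{sparse} if all diameters exceed a large absolute constant and the following holds for each $b=2^{2^j}$: every ball of radius $b^{6/5}$ meets at most $\log^2b$ members with diameter in $(\sqrt b,b]$. We let $d_*(x,x')$ be the infimum, over paths from $x$ to $x'$, of the length lying outside the balls.
\end{definition}

\begin{lemma}\label{decay}
Let $p>0$ be small and $|V|\le1$. Suppose that $w\gtrsim p$ outside a set whose $3$-neighbourhood is covered by a sparse family with diameters at most $3p^{-2}$. If $(H_X-1-V)\psi=0$ outside a closed set $S$, then
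\begin{align}
\int w\,e^{cp\,d_*(x,S)}|\psi|^2dx&\lesssim\|\psi\|_w^2,\label{dec1}\\
|\psi(x)|&\le e^{-cp\dist(x,S)}\|\psi\|_w\,s(x)^{1/2}\quad\mbox{if }\dist(x,S)\ge p^{-3},\ x\notin X.\label{dec2}
\end{align}
\end{lemma}

\begin{proof}
Put $\phi=cp\,(d_*(\cdot,S)-3)_+$. It vanishes near $S$ and is constant near each obstacle. The boundary conditions are real, so
\[
\int(e^\phi-1)w|\psi|^2=\Im\int e^\phi\,\overline\psi\,\nabla\phi\cdot\nabla\psi .
\]
We have $w\gtrsim p$ within distance $1$ of the support of $\nabla\phi$. By the interior gradient estimate, the right hand side is at most $\frac12\int e^\phi w|\psi|^2$ for small $c$. This proves \eqref{dec1}.

Let $\Lambda=\dist(x,S)\ge p^{-3}$. Then $d_*(x,S)\ge\Lambda/3$ by Lemma \ref{geometry}. Let $\chi$ be a Lipschitz function of $d_*(\cdot,S)$ that passes from $0$ to $1$ on $[\Lambda/10,\Lambda/10+1]$. Green's formula gives $|\psi(x)|=|\int\nabla\chi\cdot(\psi\nabla G_x-G_x\nabla\psi)|$. The gradient estimate, \eqref{dec1} and \eqref{ward} now give \eqref{dec2}.
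\end{proof}

\section{Poisson configuration and regular energies}

We first separate the close obstacles from the others, in such a way that the others remain a function of an independent Poisson process.

\begin{proposition}\label{leaders}
Let $d_0>0$ and $b_0=4\pi d_0^3/3$. The marked configuration $Y$ on $\T$ can be obtained from two independent marked Poisson processes $\cP$ and $\cP'$ of \textit{proposals}, with intensities $p_0=\rho e^{-\rho b_0}$ and $\rho-p_0\le b_0\rho^2$. Each point of $\cP'$ carries a non-empty cloud of points within distance $d_0$. Link two proposals if their distance is at most $2d_0$. Then each connected component produces a subset of its points and clouds, depending on that component only. A component contained in $\cP$ produces a $d_0$-separated set, and an isolated point of $\cP$ produces itself.
\end{proposition}

\begin{proof}
Give the points of $Y$ independent uniform times in $[0,1]$, and scan them in that order. Call a point a leader if it is outside the $d_0$-balls about all earlier leaders. Given the leaders, the other points form a Poisson process on the region of space and time covered by these balls.

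We can therefore generate $Y$ as follows. Take proposals of intensity $\rho$, each with a time and an independent Poisson cloud on its ball times $[0,1]$. Accept a proposal if it is not yet covered. In that case also keep those points of its cloud that have later times and lie in the newly covered region. Let $\cP$ consist of the proposals with empty cloud, and $\cP'$ of the others. All points receive independent parameters of law $\nu$.
\end{proof}

Call an open cube $Q$ \textit{$\zeta$-resonant} if some $u\ne0$ in the domain of $H$ has compact support in $Q$ and $\|(H-1)u\|\le\zeta\|u\|$. This depends only on the obstacles in $Q$.

\begin{proposition}\label{ids}
\begin{enumerate}
\item[(1)] $\P(Q\mbox{ is $\zeta$-resonant})\le|Q|\,(N(1+2\zeta)-N(1-2\zeta))$.
\item[(2)] If $\rho E^{-3/2}$ is small, the irregular energies in $[E,2E]$ have measure at most $CE\exp(-\frac12\log^2(\rho E^{-3/2}))$.
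\item[(3)] If in addition $\nu$ is supported in $(-\infty,0]$, then $E$ is regular.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Fill a large cube with disjoint translates of $Q$. The functions $u$ in the resonant translates have disjoint supports. So the Dirichlet operator has at least that many eigenvalues in $[1-\zeta,1+\zeta]$. Take expectations and use Theorem \ref{known}.

(2) Each obstacle is a perturbation of rank one, so $N(E)\le CE^{3/2}+\rho$. At an irregular energy, the maximal function of $dN|_{[0,4E]}$ is at least $cE^{1/2}\exp(\frac12\log^2(\rho E^{-3/2}))$. Apply the weak type $(1,1)$ inequality.

(3) Scaling gives $N(\theta^2E;\rho,\alpha)=\theta^3N(E;\rho/\theta^3,\alpha/\theta)$. Adding obstacles extends the quadratic form, and the form increases with each $\alpha_y$. If $\theta\ge1$ and $\alpha_y\le0$, then $\alpha_y/\theta\ge\alpha_y$, and so $N(\theta^2E)\le\theta^3N(E)$. Thus the left hand side of \eqref{regular} is at most $C\zeta E^{3/2}$.
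\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{lemma}\label{key}
Let $\nu([-a,a])\ge1/2$, let $\rho\le\rho_*(a)$, and suppose that $E=1$ is regular. There is a sequence of numbers $p\to0$ with the following property. For each of them and all large $L$, one can construct a random state on $\T$, jointly with $Y$, such that
\begin{enumerate}
\item[(i)] $|A|\ge0.9L^3$, and $|V|\lesssim p\lesssim w$ on $A$;
\item[(ii)] $\Im G(x,x')\ge c>0$ whenever $x$ and $x'$ lie in the same active cube;
\item[(iii)] the expected number of obstacles in which $X$ and $Y$ differ is at most $p^2L^3$.
\end{enumerate}
The constants do not depend on $p$ or $L$.
\end{lemma}

We first deduce the theorem from this lemma.

\begin{proof}[Proof of Theorem \ref{main}]
Fix an energy as in the theorem at which $N$ has a finite derivative, and scale it to $1$. Let $\varphi\ge0$ be a unit vector supported in $[0,1]^3$, and let $\varphi_j$ be its lattice translates. Let $H^L$ be the operator on $\T$ with obstacles $Y$. For a small constant $\theta$ put
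\[
\eta=\theta p,\qquad I_j=\Im(\varphi_j,(H^L-1-i\eta)^{-1}\varphi_j).
\]

Let $P$ be the spectral projection of $H^L$ on $[1-\eta,1+\eta]$, and put $\widetilde H=H^L+3\eta P$. The spectral theorem gives $\|(\widetilde H-1)^{-1}\varphi_j\|^2\le2I_j/\eta$. The inverse $\widetilde G=(\widetilde H-1-V)^{-1}$ exists, because a null vector would vanish on $A$ and so be a null vector of $\widetilde H-1$. It satisfies the last bound in \eqref{ward}. From $\widetilde G=(1+\widetilde GV)(\widetilde H-1)^{-1}$ we get
\[
\|\widetilde G\varphi_j\|_w^2\lesssim I_j/\theta .
\]
On the other hand, (ii) gives $\|G\varphi_j\|_w^2=\Im(\varphi_j,G\varphi_j)\ge c_\varphi>0$ for active cubes $j$.

Let $\mathcal J$ be the set of active cubes with $I_j<\theta^2$. On the span of the corresponding $\varphi_j$, the operator $w^{1/2}(G-\widetilde G)$ has norm $O(p^{-1/2})$. Its rank is at most $k=\tr P+\#(X\triangle Y)$. Comparing Hilbert--Schmidt norms, we obtain
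\[
c_\varphi\,\#\mathcal J\le C\theta\,\#\mathcal J+Ck/p .
\]
The periodic counting function lies between the Dirichlet and Neumann ones. Hence, for small $p$,
\[
\limsup_{L\to\infty}\E[k]/L^3\le C(N'(1)+1)\theta p+p^2 .
\]
Choose $\theta$ small, independently of $p$. Then $\E[\#\mathcal J]\le0.1L^3$ for small $p$ and large $L$. By (i) and translation invariance, $\P(I_0\ge\theta^2)\ge0.8$.

Next let $L\to\infty$, with the obstacles $Y\cap[-L/2,L/2)^3$ on $\T$. For small $\rho$ the $3$-neighbourhood of $Y$ has only bounded components. So there are cutoffs $\chi$, equal to $1$ on arbitrarily large balls, whose first two derivatives are uniformly bounded and vanish within distance $1$ of $Y$. Put $u=(H-1-i\eta)^{-1}\varphi$. Then $\chi u$ is in the domain of $H^L$ for large $L$, and $\|[\Delta,\chi]u\|\to0$ by the interior gradient estimate. Thus $I_0$ converges almost surely, and
\[
\P\big(\Im(\varphi,(H-1-i\eta)^{-1}\varphi)\ge\theta^2\big)\ge0.8
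\]
along a sequence $\eta\to0$.

Return to the original units and to a bounded set of energies. One function $\varphi$ with sufficiently small support works for all of them. For almost every such $E$, the boundary value of $\Im(\varphi,(H-E-i\eta)^{-1}\varphi)$ exists almost surely, and it is positive with positive probability. By ergodicity, almost surely it is positive for some lattice translate of $\varphi$. These boundary values are $\pi$ times the densities of the absolutely continuous spectral measures. Fubini's theorem completes the proof.
\end{proof}

\section{Replacing the damping by obstacles}

\subsection{Admissible states}

Put $M=10^9$, $n_0=100M^2$ and $\beta=10^{-3}$. Choose an integer $m\ge10n_0$, and use Proposition \ref{leaders} with $d_0=4m$. Constants may depend on $a$ and $m$. We then choose small constants $\delta,\epsilon,\kappa$ in this order, and finally take $\rho$ small. The symbol $o(1)$ refers to $\rho\to0$. A constant $C$ multiplying $\epsilon$ or $\delta$ will not depend on $\delta,\epsilon,\kappa$.

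To a \textit{level} $p\le p_0$ we attach the scales
\[
r=p^{-1/100},\qquad r_*=100m^2r,\qquad g=r^{-\beta},\qquad R=p^{-5}.
\]
Let $\bar t(z)=\int(\alpha-z)^{-1}d\nu(\alpha)$. Near $z_0=i/4\pi$ this function is analytic and bounded, and
\begin{equation}\label{tprime}
\Im\bar t(z)\gtrsim1,\qquad|\bar t'(z)|\le\Im\bar t(z)/\Im z .
\end{equation}

Our states have $V(x)=p(x)\tau(x)$, where $0<p(x)\le p$ and $\tau=\bar t(z_0)+o(1)$ on $A$, and $p(x)=0$ off $A$. Let
\[
\Omega=\{(x,u);\ x\in A,\ 0<u\le p(x)\},\qquad dW=\Im\tau(x)\,dx\,du .
\]
We give the proposals of $\cP$ independent uniform heights $u\in(0,p_0]$. At all times, those not yet revealed will form a Poisson process on $\Omega$ with intensity $dx\,du$.

For real $f\in L^2(\Omega)$, real $v\in H^1(\T)$ and a weight $\omega$, define
\begin{align}
D(f)&=\frac12\iint|G|^2(f-f')^2\,dW\,dW'=\int sf^2\,dW-\iint|G|^2ff'\,dW\,dW',\label{dirichlet}\\
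\cN_\omega(f,v)&=c_0\int_\Omega\omega\,(f-v)^2\,dx\,du+\frac\kappa{p_0}\int_\T\omega|\nabla v|^2,\qquad c_0=\frac{\Im\bar t(z_0)}{4\pi}.\notag
\end{align}
Primes refer to the second variable, and the two expressions for $D$ agree by \eqref{ward}. Let $A^1$ be the $1$-neighbourhood of $A$. Let $\widehat G_x$ be $G_x$ set to zero on the unit ball about $x$. Let $K$ be the operator on $L^2(\Omega)$ with kernel $G(x,x')^2$.

\begin{definition}
Let $p^{1/3}\le q\le p^{1/50}$. A state is \textit{admissible} with parameters $p,q,\gamma,Z$ if $p(x)=p$ and $\tau(x)=\bar t(G(x,x))$ on $A$, and the following hold.
\begin{enumerate}
\item[(A1)] The $3$-neighbourhood of $\{p(x)<p/2\}$ is covered by a sparse family with diameters at most $3p^{-2}$.
\item[(A2)] $|G(x,x')-G_0(x-x')|\le\gamma\langle x-x'\rangle^{-\beta}$ on $A\times A$.
\item[(A3)] $\int p(y)|\widehat G_x(y)|^4dy\le q$ for $x\in A$.
\item[(A4)] $\|K\|\le\delta+\gamma$.
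\item[(A5)] $D(f)\ge(1-\delta-\gamma)\inf_v\cN_1(f,v)$ and $D(v)\le(\Theta+\gamma)\cN_1(v,v)$, with a fixed constant $\Theta$.
\item[(A6)] For all unit cubes $B,B'$, both $\int_{B\cap A^1}s$ and the $L^2$-norm of $G$ on $(B\cap A^1)\times(B'\cap A^1)$ are at most $Z$.
\end{enumerate}
\end{definition}

We shall always have $\gamma=o(1)$ and $\log Z\le|\log p|^3$. By interior regularity in each variable, (A6) implies that $G-G_0$ is locally H\"older continuous on $A\times A$, with exponent $1/2$ and constant $CZ$. Lemma \ref{decay} applies by (A1). We call a term \textit{negligible} if it carries the exponential factor in \eqref{dec2}. That factor beats every power of $Z/p$ and of the distance.

The initial state has $X=\emptyset$, $A=\T$, $p=p_0$ and constant $\tau$. Then $G$ is the periodization of $e^{ik|x|}/4\pi|x|$, where $k^2=1+p_0\tau$. For large $L$, the equation for $\tau$ is solved by contraction. Conditions (A2), (A3) and (A6) follow directly, and the Fourier transform gives $\|K\|\lesssim p_0|\log p_0|$.

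In the limit $L\to\infty$, the symbol of $D$ on functions of $x$ is
\[
(1+o(1))\,c_0p_0\Big(1-\frac{\arctan l|\xi|}{l|\xi|}\Big),\qquad l=\frac1{2\Im k}\asymp\frac1{p_0}.
\]
The symbol of $\inf_v\cN_1$ is $c_0p_0z/(1+z)$ with $z=\kappa|\xi|^2/c_0p_0^2$. The part of $f$ with mean zero in $u$ contributes only to $\int sf^2dW$. So (A5) holds if $\kappa$ is small, $\Theta$ is large, and $L$ is large.

\subsection{Trials}\label{s-trials}

A \textit{sweep} starts from an admissible state $G^0$, keeps $\tau$ fixed, and performs finitely many \textit{trials} in succession. Each trial acts within distance $r_*$ of a cube $Q$ of side between $R$ and $2R$, and has the weight $\omega(x)=e^{-\dist(x,Q)/R}$. The weights of one sweep will have a bounded sum.

During a trial, $p(y)$ decreases at a predictable rate $\lambda(y)\lesssim p(y)$. A proposal is revealed when $p(y)$ reaches its height. Thus proposals arrive with intensity $\lambda(y)dy$. Put $\mu=\sup_{x\in A}\int\lambda|G_x|^2\lesssim1$. There are three kinds of trials.
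\begin{itemize}
\item A \textit{layer trial} has $\lambda=p\,1_{Q\cap A}$ and duration $T=\epsilon$.
\item An \textit{initial trial} has $p=p_0$, $\lambda=0$ and $T=1$. The unrevealed proposals of $\cP'$ in $Q$ arrive at independent uniform times.
\item A \textit{draining trial} is a sequence of drains. In a drain one chooses a union of active cubes, lets $\lambda(y)=p(y)$ on it until $p(y)$ vanishes, and then deletes it from $A$. The sets will be chosen so that (A1) persists and $\mu\le p^{1/10}$. The total duration will satisfy $T\le g^{-1/100}$.
\end{itemize}
A drain formally takes infinite time, but we count its duration as $|\log p|^4$. After that time $\lambda$ decays exponentially from $\exp(-|\log p|^4)$, and by (A2) and (A6) all remaining compensators are smaller than any power of $\exp(-|\log p|^3)$.

When a proposal arrives at $y$, the state \textit{jumps}. We reveal all proposals in the active cubes within distance $r$ of $y$, and repeat this around each point found. In an initial trial we also reveal $\cP'$ within distance $10mr$ of each point found. If more than $m$ points appear, clouds included, we stop the trial without changing the state. Otherwise the explored cubes form a \textit{zone} $U$ within distance $r_*$ of $y$. We delete $U$ from $A$ and insert the obstacles given by Proposition \ref{leaders}.

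Let $p_*(y)=\min(p(y),(1-\epsilon)p)$, which is comparable to $w(y)$. The norms $\|\cdot\|_j$ refer to $p_*(y)dy$. Put
\[
d(x)=G(x,x)-G^0(x,x),\qquad q(x)=\|\widehat G_x\|_4^4,\qquad\ell(x)=\|\widehat G_x\,d\|_2^2 .
\]
Let $K_*$ be the compression of $K$ to the heights $u\le p_*(x)$. The \textit{running bounds} are (A1)--(A6), with $2q$ in place of $q$, together with
\[
|d|\lesssim g^{1/2},\qquad\ell\le\bar\ell:=q^{3/4}.
\]
Note that $|\bar t(G(x,x))-\tau(x)|\lesssim|d(x)|$. For a quantity $F$ attached to a jump, $\av F$ denotes its conditional mean per unit time.

\begin{lemma}\label{jump}
Under the running bounds, a jump changes $G$ by
\begin{equation}\label{jumpform}
\Delta G(x,x')=t\,G_x(y)G_{x'}(y)+\int G_x\,\cT G_{x'}\,d\sigma,\qquad t=(\alpha_y-G(y,y))^{-1}.
\end{equation}
Here $\sigma$ is a measure on $U$ of bounded mass, $\|\cT\|_{L^2(\sigma)}\lesssim1$, and for $\Phi\ge0$
\begin{equation}\label{intensity}
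\av{{\textstyle\int}\Phi(y,y')\,d\sigma(y')}\lesssim\iint_{|y-y'|\le r_*}p(y)p(y')\Phi\,dy\,dy'+pr_*^3\int p(y)\Phi(y,y)\,dy .
\end{equation}
In an initial trial the first term of \eqref{jumpform} is absent, and $x,x'$ must be at distance at least $r/2$ from the new obstacles.
\end{lemma}

\begin{proof}
By (A2), $G$ has norm $O(pr_*^3)$ on $L^2(U,p(y')dy')$. So removing $V$ on $U$ gives a Green function $G^U=G+G\cT_UG$, with $\cT_U$ bounded on that space. Moreover $G^U-G=O(pr_*^3)$ on $U\times U$.

Inserting the obstacles adds $\sum T_{ij}G^U_{y_i}\otimes G^U_{y_j}$, where $(T_{ij})$ is the inverse of $(\alpha_i\delta_{ij}-G^U(y_i,y_j))$. For at most $m$ points that are $4m$-separated, the matrix $\Im G^U(y_i,y_j)$ is diagonally dominant by (A2). Hence $(T_{ij})$ is bounded. If $y$ is the only proposal found, then $T_{11}=t+O(pr_*^3)$, and we may take
\[
\sigma=p(y')1_U\,dy'+pr_*^3\delta_y .
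\]
Otherwise we add a unit mass at each proposal found, including $y$. The unrevealed proposals have intensity $p(y')dy'$, and this gives \eqref{intensity}.

In an initial trial, let $\mathcal B$ be the union of balls given by Lemma \ref{cluster} for the new obstacles. The rule for revealing $\cP'$ keeps $\mathcal B$ away from earlier zones, so $\mathcal B\subset U$. On $\mathcal B\times\mathcal B$, the function $G^U-G_0$ is $o(1)$ and solves the Helmholtz equation in each variable. Let $\mathsf S=(\Im G_0(y_i-y_j))$. Lemma \ref{cluster}, used in both variables, gives $(\Im G^U(y_i,y_j))\ge\mathsf S/2$. Thus $\|\mathsf S^{1/2}(T_{ij})\mathsf S^{1/2}\|\le2$. By the same lemma, $(T_{ij})$ defines a bounded bilinear form on the solutions in $L^2(\mathcal B)$. Take $\sigma=(p1_U+1_{\mathcal B})dy'$. Then \eqref{intensity} holds because $\cP'$ has intensity $O(p_0^2)$.
\end{proof}

We put $h(x)=\|G_x\|_{L^2(\delta_y+\sigma)}$, so that $|\Delta G(x,x')|\lesssim h(x)h(x')$. Define
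\[
\Xi(x)=\sum_{\rm jumps}h(x)^2+\int\!dt\int\lambda|G_x|^2 .
\]
The total change of $G(x,x')$ in a trial is $O(\Xi(x)^{1/2}\Xi(x')^{1/2})$.

\begin{lemma}\label{energy}
Assume the running bounds, and let $\bar v$ be the mean of $v$ on $Q$.
\begin{enumerate}
\item[(1)] Suppose that $0\le\phi\le\phi_0\le1$, that $\|\phi\|_2^2\lesssim k$ with $k\ge1$, and that $\phi$ is negligible beyond distance $R$ from $Q$. Then
\[
\int\phi^2\big((f-v)^2+(v-\bar v)^2\big)dW\lesssim(\phi_0^2+kp^{1/3})\,\cN_\omega(f,v).
\]
\item[(2)] Let $E_y=\int|G_y|^2(f-v(y))^2dW$. Then $\int\omega(y)p(y)E_y\,dy\lesssim\cN_\omega(f,v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Use the Sobolev inequality $\|v-\bar v\|_{L^6}\lesssim\|\nabla v\|_{L^2}$ on the tripled cube, together with $\|p(\cdot)\phi^2\|_{L^{3/2}}\lesssim kp^{1/3}$.

(2) Split $f-v(y)=(f-v)+(v-v(y))$. The first part is bounded by \eqref{ward}. For the second part and pairs at distance at most $R$, cover $\T$ by cubes of side $R$. On each cube, apply the upper bound in (A5) to a cutoff of $v$ minus its local mean, and use the Poincar\'e inequality.

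In both statements the remaining terms are negligible, by the Poincar\'e inequality on larger cubes.
\end{proof}

\subsection{Estimates for one trial}

\begin{proposition}\label{trial}
Let $\epsilon'=\epsilon$ for a layer trial and $\epsilon'=0$ otherwise. Suppose that the earlier trials of the sweep satisfied (T0)--(T6) below. Conditionally on the past, with probability at least $1-p^{n_0}$ these statements hold throughout the present trial. All changes are measured from its start, at points that are still active.
\begin{enumerate}
\item[(T0)] Each ball of radius $p^{-1/10}$ contains at most $m$ of the points revealed.
\item[(T1)] $G(x,x')$ changes by at most $g^{1/2}\langle x-x'\rangle^{-\beta}\omega(x)$.
\item[(T2)] $q(x)$ increases by at most $(C\epsilon'\delta+g^{1/4})\,q\,\omega(x)$.
\item[(T3)] $\ell(x)$ increases by at most $(C\epsilon'+g^{1/4})\,\bar\ell\,\omega(x)$.
\item[(T4)] For real $f$, the form $(f,K_*f)$ changes by at most $(C\epsilon'\delta^2+g^{1/4})\int\omega f^2dx\,du$.
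\item[(T5)] Every $f$ on the current $\Omega$ has an extension to the initial $\Omega$ such that, for all $v$,
\[
D(f)\ge D_{\rm in}(f)-g^{1/4}\cN_\omega(f,v),\qquad D(v)\le D_{\rm in}(v)+g^{1/4}\cN_\omega(v,v).
\]
Here $D_{\rm in}$ and $\cN_\omega$ refer to the start of the trial.
\item[(T6)] On the initial $A^1$, the local bounds in (A6) grow by a factor of at most $p^{-C}$. Their change is negligible beyond distance $p^{-3}$ from the region where the trial acts.
\end{enumerate}
\end{proposition}

\begin{proof}
Stop at the first violation. The weights have a bounded sum and $\epsilon$ is small, so the running bounds hold until then. For (A5), extend $f$ backwards through all trials of the sweep, and then choose $v$ for $G^0$. Conditions (A1) and (A6) are checked when the sweeps are specified, in sections \ref{s-stage} and \ref{s-defects}. By \eqref{dec2}, in (T1)--(T3) we need only consider points within distance $R$ of $Q$.

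\smallskip\noindent\textit{Step 1: (T0) and (T6).}
The Poisson tail bounds the probability that (T0) fails by $CR^3p^{0.7m}$.

The mean of the first term in \eqref{jumpform} is $\int\lambda\,\bar t(G(y,y))\,G_y\otimes G_y\,dy$. The continuous change of $G$ is $-\int\lambda\tau\,G_y\otimes G_y\,dy$. Together with \eqref{intensity}, this shows that for each $x$ the drift of $s(x)$ is $O(g^{1/2})s(x)$. The compensator of $\Xi(x)$ has rate $O(s(x))$. Hence $\E[\Xi(x)]\lesssim(1+T)s_{\rm in}(x)$.

Integrate this over the part of $A^1$ within distance $p^{-3}$ of the trial, and use Markov's inequality. With \eqref{dec2} we obtain (T6).

By the resulting H\"older continuity, it suffices to prove (T1)--(T3), with half the stated bounds, on a net of $\exp(C|\log p|^3)$ points or pairs. We choose the net separately in each unit cube.

\smallskip\noindent\textit{Step 2: common bounds.}
From now on we set $h$ and $\Delta G$ to zero at points of the zone. By (A2), (A3) and \eqref{intensity},
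\begin{equation}\label{hb}
h\lesssim g,\quad\|h\|_2\lesssim1,\quad\|h\|_4^4\lesssim q,\quad
\av{h(x)^2}\lesssim\mu+p^{1/2},\quad\av{h(x)^4}\lesssim q .
\end{equation}
The drift of $G_x$ is
\begin{equation}\label{drift}
b_x=G\big(\lambda\,(\bar t-\tau)\,G_x\big),\qquad\|b_x\|_\infty\lesssim(\mu\bar\ell)^{1/2},\quad\|b_x\|_2\lesssim\bar\ell^{1/2},
\end{equation}
up to an error. The error comes from $\sigma$ and from discarding the zone. By \eqref{intensity} and $\int_{|y-x|\le r_*}p|G_x|^2\lesssim pr_*^3$, it is $O(p^{1/2})$ pointwise.

For a test function $\phi$ put $H_\phi=\|G(p_*\phi1_{U^c})\|_{L^2(\delta_y+\sigma)}$. Then
\begin{equation}\label{bessel}
\Big|\int p_*\phi\,\Delta G_x\Big|\lesssim h(x)H_\phi,\qquad H_\phi\le\int p_*|\phi|h,\qquad\av{H_\phi^2}\lesssim\|\phi\|_2^2 .
\end{equation}
The last bound follows from the operator bound in \eqref{ward} and from
\[
|G(p_*\phi1_U)|^2\lesssim pr_*^3\int_{|x-y|\le r_*}p_*|\phi|^2dx\quad\mbox{on }U .
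\]
The same two facts and \eqref{intensity} show that the error in \eqref{drift}, tested against $\phi$, is $O(p^{1/2}\|\phi\|_2)$.

\smallskip\noindent\textit{Step 3: (T1).}
By (A2), the jumps of $G(x,x')$ are $O(g\langle x-x'\rangle^{-\beta})$. The predictable quadratic variation is $O(Tq)$, and the total drift is $O(T\bar\ell^{1/2})$. We have $\bar\ell^{1/2}\le p^{0.0075}$, whereas $\langle x-x'\rangle^{-\beta}\gtrsim p^{0.005}$. Freedman's inequality \eqref{freedman} bounds the failure probability for one pair by $C\exp(-cg^{-1/2})$. This is enough for the net.

\smallskip\noindent\textit{Step 4: (T2).}
Decreasing $p_*$ only lowers $q(x)$. The jumps caused by $\Delta G$ are $O(gq)$. Their linear part is tested against $\phi=|\widehat G_x|^2\overline{\widehat G_x}$, for which
\[
\|\phi\|_{4/3}\lesssim q^{3/4},\qquad\|\phi\|_2^2\lesssim g^2q+pr^3\lesssim g^2q,\qquad H_\phi\lesssim q .
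\]
Its drift is $O(q^{3/4}\bar\ell^{1/2}+p^{1/2}q^{1/2})=O(gq)$. Its quadratic variation has rate at most $C\av{h(x)^4}^{1/2}\av{H_\phi^4}^{1/2}\lesssim gq^2$.

Put $F=|\widehat G_x|^2$. The non-linear part of a jump is $O(h(x)^2\int p_*Fh^2+h(x)^4q)$. Its mean is at most
\begin{equation}\label{quad}
C\iint\lambda(y)F(y)\,|G(y,y')|^2\,p_*(y')F(y')\,dy\,dy'+O(gq).
\end{equation}
This is $O(\mu q+gq)$, which suffices except in a layer trial.

In a layer trial, apply \eqref{dirichlet} and (A5) to $F$. Since $s\Im\tau=c_0+o(1)$, for some $v$ we have
\[
\iint|G|^2FF'\,dW\,dW'\le\int_\Omega\big(C\delta F^2+CF|v|-cv^2\big)dx\,du-\int_\T|\nabla v|^2 .
\]
By Lemma \ref{geometry}, $p(x)\ge p/2$ on most of every cube of side $R$. Hence $\|v\|_{L^6(\T)}^2\lesssim\int_\T|\nabla v|^2+\int_\Omega v^2$. So \eqref{quad} is at most a constant times
\[
\delta q+\|p(\cdot)F\|_{L^{6/5}}^2\lesssim\delta q+(pq)^{1/3}\lesssim\delta q .
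\]
This is where three dimensions are essential. By \eqref{freedman}, the martingale part is at most $g^{1/3}q$, except with probability $C\exp(-g^{-1/4})$.

\smallskip\noindent\textit{Step 5: (T3).}
Put $\psi=\widehat G_xd$. Its jump is $d\,\Delta\widehat G_x+\widehat G_x\Delta d+\Delta\widehat G_x\Delta d$, where $|\Delta d|\lesssim h^2$ and $\|hd\|_2^2\lesssim\bar\ell$. By \eqref{hb}, each of the three terms has norm $O(g\bar\ell^{1/2})$. Their mean squared norms are $O((\mu+p^{1/2})\bar\ell)$, $O(q)$ and $O(q)$.

Consider their inner products with $\psi$, including the continuous changes.
\begin{itemize}
\item The first has the test function $\phi=\overline\psi d$, with $\|\phi\|_2^2\lesssim g\bar\ell$ and $H_\phi\lesssim\bar\ell$. Its drift is $O(g^{1/2}\bar\ell)$. As in Step 4, its quadratic variation has rate $O(q^{1/2}\bar\ell^{3/2})$.
\item The second has drift $O(\mu^{1/2}\bar\ell+p^{1/2}\bar\ell^{1/2})$ by \eqref{drift}.
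\item The third has mean at most
\[
C\int p_*|\psi|\,\av{h(x)^2h^2}^{1/2}\av{h^4}^{1/2}\lesssim(\bar\ell q)^{1/2}.
\]
\end{itemize}
The last two have quadratic variation of rate $O(\bar\ell q)$. Since $(q/\bar\ell)^{1/2}=q^{1/8}\le g$, inequality \eqref{freedman} gives (T3).

\smallskip\noindent\textit{Step 6: (T5).}
Let $a_y^*$ be the mean of $f$ with respect to $|G_y|^2dW$. Let $a_y$ be the corresponding mean outside the ball of radius $r_*$ about $y$. Define
\[
\Lambda_y(F)=-i\int G_y^2F^2\,dW-2\iint\overline G\,(G_yF)(G_yF)'\,dW\,dW' .
\]
By \eqref{ward}, $|\Lambda_y(F)|\le3\int|G_y|^2F^2dW$. Differentiate \eqref{dirichlet} with respect to $p(y)$. The result is unchanged if a constant is subtracted from $f$, and we subtract $a_y^*$. Between jumps we get
\begin{equation}\label{Dflow}
\frac{d}{dt}D(f)=-\int\lambda(y)\Big\{\Re\big(\tau\Lambda_y(f-a_y^*)\big)+s\Im\tau\,\big(f(y,p(y))-a_y^*\big)^2\Big\}dy .
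\end{equation}

At a jump put $F=(f-a_y)1_{U^c}$ and
\[
\mathcal Y(f)=D_{\rm after}(F)-D_{\rm before}(F)=\int(\Delta s)F^2\,dW-\iint\Delta(|G|^2)\,FF'\,dW\,dW' .
\]
The operator $F(\Delta G)F$ on $L^2(dW)$ has trace norm $O(\int h^2F^2dW)$. Hence $|\mathcal Y|\lesssim\int h^2F^2dW$. In the same way, the second term of \eqref{jumpform} contributes at most $CJ_\sigma$ to $\mathcal Y$, where
\[
J_\sigma=\iint|G_{y'}|^2F^2\,dW\,d\sigma(y').
\]
The first term contributes $\Re(t\Lambda_y(F))-|t|^2(\int|G_y|^2F\,dW)^2$. This differs from $\Re(t\Lambda_y(f-a^*_y))$ by $O((E_yJ_0)^{1/2})$, where
\[
J_0=\int_{|x-y|\le r_*}|G_y|^2(f-a_y)^2dW\lesssim E_y .
\]
We have $(a_y-v(y))^2\lesssim E_y$. So Lemma \ref{energy}(2), \eqref{intensity} and the Poincar\'e inequality on balls of radius $r_*$ give $\av{J_\sigma+J_0}\lesssim pr_*^5\cN_\omega$. Therefore $\av{\mathcal Y}$ cancels the first term of \eqref{Dflow} up to $O(g^{1/2})\cN_\omega$.

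We now bound the compensated sum of the forms $\mathcal Y$. Regard them as operators on the Hilbert space of pairs $(f,v)$ modulo constants, with squared norm $\cN_\omega$. The terms $\int(\Delta s)(f-v)^2dW$ sum to a multiplication by the martingale of Step 3, which is $O(g^{1/2}\omega)$. Call the remainder $\mathcal Y^\circ$. It satisfies
\[
|\mathcal Y^\circ|\lesssim J:=\int h^2\big((f-v)^2+(v-a_y)^2\big)dW .
\]
By Lemma \ref{energy}, $\|J\|\lesssim g^2$ and $\|\av J\|\lesssim1$. Thus $(\mathcal Y^\circ)^2\lesssim g^2J$, and the predictable quadratic variation has norm $O(g^2T)$.

The Schatten $4$-norm of $\mathcal Y^\circ$ is at most $p^{-C}$. Indeed, its double integral has a Hilbert--Schmidt kernel. Its other terms contain $h(v-a_y)$, and the embedding $H^1\subset L^2$ of a cube of side $R$ has singular values $O(Rj^{-1/3})$. The total jump rate is also at most $p^{-C}$. By \eqref{jx}, the $l$-th moment of the norm of the compensated sum is at most $C_lp^{-C}g^{3(l-4)/4}$. For a large fixed $l$, this norm is at most $g^{1/2}$, except with probability $p^{2n_0}$. The same argument bounds $\sum J_\sigma$ for $f=v$ by $Cg^{1/2}\cN_\omega(v,v)$.

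These estimates hold for all $f$ simultaneously. Given $f$ on the current $\Omega$, extend it backwards in time by setting $f=a_y$ on each zone and $f(y,p(y))=a_y^*$ at each height removed. The latter is a Volterra equation. It is solvable because its kernel has small Schur norm on short time intervals. The square in \eqref{Dflow} then vanishes, and each jump of $D(f)$ equals $\mathcal Y(f)$. This gives the lower bound.

For $f=v$ we drop the square. Replacing $v$ by $a_y$ on $U$ raises $D_{\rm before}$ by at most $CJ_\sigma$. This gives the upper bound.

\smallskip\noindent\textit{Step 7: (T4).}
Argue as in Step 6, with the norm $\int\omega f^2$, with $F=f1_{U^c}$, and without subtracting constants. The jumps are Hilbert--Schmidt forms bounded by $C\int h^2f^2$. The part linear in $\Delta G$ has drift $O(g^{1/2})\int\omega f^2$. Up to the same error, the quadratic part has mean at most
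\[
C\int\lambda|K_*f|^2dy\lesssim\min(\delta^2,\mu+g)\int\omega f^2 .
\]
Apply \eqref{jx} to the real and imaginary parts.
\end{proof}

\subsection{Restoring self-consistency}\label{s-stage}

\begin{lemma}\label{reset}
Assume (A1)--(A6) and $p(x)=p$ on $A$. Put $\eta_0(x)=\bar t(G(x,x))-\tau(x)$. Suppose that $|\eta_0|\lesssim g^{1/2}$ and $\sup_{x\in A}\|\eta_0G_x\|_w\le e_0\le p^{0.007}$. Then $\tau$ can be changed so that $\tau(x)=\bar t(G(x,x))$ on $A$. Each $G_x$ changes by $O(e_0|\log p|)$ in $\|\cdot\|_w$ and uniformly on $A$. The parameter $\gamma$ grows by $O(g^{1/2})$, and $Z$ by a bounded factor.
\end{lemma}

\begin{proof}
Replace $\tau$ by $\tau+\eta$, with $\eta=\eta_0+\eta_1$. By the resolvent identity and \eqref{ward}, $G_x$ changes by $O(e_0+\|\eta_1\|_\infty)$ in both norms. The equation to be solved is
\[
\eta_1=\bar t(G_{\rm new}(x,x))-\bar t(G(x,x)).
\]
Let $K'$ have the kernel $\bar t'(G(x,x))\,pG(x,y)^2$ restricted to $1\le|x-y|\le R$. The right hand side is $K'\eta_1$ plus a remainder. The remainder is $O(e_0)$ at $\eta_1=0$, and has Lipschitz constant $O(p+e_0+\|\eta_1\|_\infty)$ in $L^\infty(A)$.

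By \eqref{tprime} and \eqref{ward}, $K'$ has norm at most $1+Cg^{1/2}$ for the norm $\sup|\cdot|/\Im\tau$. By (A4), its norm on $L^2(A)$ is at most $1/2$. Its kernel is bounded and has range $R$, so $\|K'^j\|_{\infty\to\infty}\lesssim(jR)^32^{-j}$. The two bounds give $\|(1-K')^{-1}\|_{\infty\to\infty}\lesssim|\log p|$. A contraction argument yields a solution with $\|\eta_1\|_\infty\lesssim e_0|\log p|$.

For (A2), use \eqref{dec2} beyond distance $p^{-3}$, and $e_0|\log p|p^{-3\beta}\le g$ within that distance. Differentiating as in \eqref{Dflow} shows that $D$ changes by a factor $1+O(\|\eta\|_\infty)$. The Schur test shows that $K$ changes by $O(e_0|\log p|)$. Finally, $G(x,x')$ changes by $O(\|\eta\|_\infty)\sqrt{s(x)s(x')}$ everywhere, which gives (A6).
\end{proof}

A \textit{stage} is a sweep of layer trials followed by Lemma \ref{reset}. The cubes $Q$ tile $\T$. We colour them with eight colours so that cubes of one colour do not touch, and treat one colour after another. The sweep starts with $q(x)\le(1-\epsilon)q$ and $\|K_*\|\le(1-\epsilon)(\delta+\gamma)$. If all trials succeed, then $e_0\lesssim q^{3/8}$. Since $\delta$ is small, the result is admissible with parameters
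\begin{equation}\label{stage}
(1-\epsilon)p,\qquad(1-\epsilon)^{1/3}q,\qquad\gamma+Cg^{1/4},\qquad p^{-C}Z .
\end{equation}

For (A1), cover each zone by a ball of radius $2r_*$. The diameters in $(\sqrt b,b]$ come from $O(\log b)$ stages. For these stages $b^{6/5}\ll p^{-1/10}$, so (T0) shows that a ball of radius $b^{6/5}$ meets only $O(\log b)$ of the covering balls.

Before the first stage we make one sweep of initial trials in the same order, with $q=p_0^{1/50}/2$, and apply Lemma \ref{reset}. This disposes of $\cP'$.

If a layer or initial trial fails, we return to the state at its start. We replace the proposals that were then unrevealed within distance $R$ of $Q$ by an independent copy, and repeat the trial, until it succeeds. The $2R$-neighbourhood of $Q$ is declared \textit{defective}. In this way \eqref{stage} always holds, and the unrevealed proposals remain Poisson. Outside the defective set, the obstacles of the state are exactly those of $Y\setminus A$.

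\section{Removal of the defects}\label{s-defects}

Put $p_n=p_0^{M^n}$. \textit{Epoch $n$} consists of the stages leading from $p_n$ to $p_{n+1}$, followed by the repairs described below. We let the step vary in $[\epsilon/2,\epsilon]$ so that the endpoints fit. The epoch starts with $q=p_n^{1/50}$ and $\log Z\le\frac12|\log p_n|^3$. By \eqref{stage}, at the level $p=p_{n+1}$ we may take
\[
q=p^{1/4},\qquad\log Z\le M^{-3}|\log p|^3 .
\]

Tile $\T$ by \textit{$n$-blocks} of side between $L_n=p_{n+1}^{-5}$ and $2L_n$. An $n$-block is \textit{bad} if one of the following occurs.
\begin{enumerate}
\item[(B1)] A trial centred in it fails in epoch $n$. The initial sweep counts as part of epoch $0$.
\item[(B2)] A repair centred in it is refused in epoch $n$.
\item[(B3)] Within distance $10L_n$ there are $5M$ bad $(n-1)$-blocks at mutual distances at least $200L_{n-1}$.
\end{enumerate}
We shall arrange that, after epoch $n$, the defective set lies within distance $15L_n$ of the bad $n$-blocks.

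Let $n\ge1$ and $p=p_{n+1}$. A \textit{core} is the $15L_{n-1}$-neighbourhood of a bad $(n-1)$-block. Link two cores if their distance is at most $p^{-4}$, and call the components \textit{groups}. We try to repair each group having a core at distance at least $10L_n$ from all $n$-blocks that are already bad. By (B3), such a group has $O(1)$ cores, and each $n$-block meets $O(1)$ such groups. No other defect lies within distance $p^{-4}$ of the group. All cores that are not repaired lie within distance $15L_n$ of bad $n$-blocks, as required.

\subsection{Spreading out the emitted waves}

We make one sweep, with one draining trial for each chosen group. The first drain removes the cubes within distance $r$ of the cores. We then look at the true configuration $Y$ in the cores. It is determined by revealed or discarded proposals, so the unrevealed ones remain Poisson.

Let $k$ be the number of obstacles in the cores in which $X$ and $Y$ differ. If $k=0$, there is nothing more to do. If $k>p^{-25/M}$, we refuse the repair. In that case some nearby $(n-1)$-block contains more than $L_{n-1}^4$ points of $Y$. Otherwise let $\Psi$ and $\sM$ be as in \eqref{krein} for this change of obstacles. They evolve with the state.

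Let $B^*$ be the $p^{-7/2}$-neighbourhood of the cores. Let $S=A^1\cap B^*$ and $\Psi_{\rm in}=\Psi$, both taken just after the first drain. Let $\sR$ be the real part of the Gram matrix of $\Psi_{\rm in}$ in $L^2(S)$. It is positive definite by unique continuation. Put
\begin{gather*}
Z_1=\exp(M^{-2}|\log p|^3),\qquad\zeta=\exp(-M^{-1}|\log p|^3),\qquad\vartheta=p^{1/100},\\
\sN=\sM+\zeta\sR,\qquad\Pi(x)=\Psi(x)\sN^{-1}\Psi(x)^* .
\end{gather*}
Then $\int w\Pi\le k$.

\begin{lemma}\label{spread}
The trial can be continued, within distance $p^{-2}$ of the cores, so that with probability at least $1-3p^{n_0}$ it satisfies (T0)--(T6) and ends with
\begin{equation}\label{flat}
\sup_A\Pi\le p^{0.009},\qquad\|\Psi\xi\|_{L^2(S)}^2\le Z_1(\xi,\sR\xi)\quad(\xi\in\mathbf C^k).
\end{equation}
\end{lemma}

\begin{proof}
As in Step 1 above, $\sM$ is a martingale up to a drift $O(g^{1/2})\sM$. Define the quadratic form $\Xi(\xi)$ like $\Xi(x)$, with $\Psi\xi$ in place of $G_x$. Its compensator has rate $O(\sM)$, and initially $\sM\lesssim\sR$. By Markov's inequality for the trace, $\Xi\le p^{-2n_0}\sR$ except with probability $p^{n_0}$. We stop if this fails. Until then $\sM\le Z_1\sR$, and the second bound in \eqref{flat} holds.

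An \textit{attempt} consists of two drains. First drain the union $U_1$ of the active cubes $B$ with $\int_B\Pi>\vartheta$. Then drain the union $U_2$ of those with $\int_B\Pi>8\vartheta$ for the new $\Pi$. We finish if now $\int_B\Pi\le100\vartheta$ for all active cubes. Both sets have $p|U_j|\lesssim k/\vartheta$. Hence $\mu\lesssim p+(qk/\vartheta)^{1/2}\le p^{1/10}$, as required.

Let $\sN,\Psi$ be the values before the first drain of an attempt, and $\sN',\Psi'$ the values after it. We say that the attempt \textit{collapses} unless $\sN'\ge\sN/2$. We claim that, apart from an event of probability $o(1)$, an attempt either stops, collapses or finishes.

Put $\psi=(\Psi'-\Psi)\sN^{-1/2}$. A jump changes $\Psi\xi$ by $O(h\|\Psi\xi\|_{L^2(\delta_y+\sigma)})$, and the expected number of jumps is at most $p|U_1|$. Use the triangle and Schwarz inequalities for the jumps and for the continuous change. The singular part of $G$ is handled by Young's inequality. We obtain
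\[
\E\|\psi\|_4\lesssim k\,q^{1/4}(k/\vartheta)^{1/2}|\log p|^4 .
\]
So $\|\psi\|_4^4\le p^{0.21}$ with probability $1-o(1)$. If there is no collapse, then $\Pi'\le4\Pi+4|\psi|^2$. Each cube of $U_2$ then has $\int_B|\psi|^2>\vartheta$. It follows that
\[
p|U_2|\lesssim p^{0.19},\qquad p\int_{U_2}\Pi'\lesssim p^{0.2}.
\]
With probability $1-o(1)$ there is no proposal in $U_2$, and the second drain only removes $V$ there. Since $p\|1_{U_2}G1_{U_2}\|_{\rm HS}=o(1)$, this changes the normalized $\Psi'$ by $O(p^{0.1})$, uniformly on $A$ and in $\|\cdot\|_w$. So we finish, and the claim is proved.

For either drain, let $z_j$ be the eigenvalues of the new $\sN$ relative to the old one. Then $\E[\sum_j(z_j-1)]\lesssim kg^{1/2}|\log p|^4=o(1)$. Also $\log z\le z-1$, with a gap of at least $c$ when $z\le1/2$. Hence, over one attempt,
\[
\E[\Delta\log\det\sN]\le o(1)-c\,\P(\mbox{collapse})\le-c/2+c\,\P(\mbox{stop or finish}).
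\]
We always have $\sN\ge\zeta\sR$, and $\sN\le2Z_1\sR$ at the start of an attempt. So the expected number of further attempts is always $O(k|\log p|^3)$. By Markov's inequality in successive runs, the trial stops or finishes within $k|\log p|^5$ attempts, except with probability $p^{n_0}$. We allow this many. The duration is then $O(k|\log p|^9)$, which is less than $g^{-1/100}$.

The covering balls that existed before this sweep have diameter $O(r)$. By \eqref{dec1} and Lemma \ref{geometry}, each drained cube therefore lies within distance $p^{-1.1}$ of the set already removed in this trial. Thus the trial stays inside balls of radius $p^{-2}$ about the cores. We add these balls to the sparse family. There are $O(1)$ of them in each $n$-block, so (A1) persists.

Finally, apply Lemma \ref{remez} of degree $\lceil|\log p|^4\rceil$ to $\Psi\xi$ with $(\xi,\sN\xi)=1$. The second bound in \eqref{flat} controls the error term. This turns the bound on cube averages into the first bound in \eqref{flat} near the cores. Far away we use \eqref{dec2}.
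\end{proof}

If the trial fails, we return to its initial state, resample and declare a defect as before, and abandon the repair.

\subsection{Inserting the true obstacles}

After all draining trials, we treat the successful groups one at a time. By the proof of \eqref{dec2}, away from its own cores $\Psi\xi$ is generated by a negligible source in $A$. So operations at one group have a negligible effect on \eqref{flat} for the others.

Let $G'$ and $\xi_x$ be given by \eqref{krein}. Put $z(x)=1+s(x)^{1/2}+\|G_x\|_{L^2(S)}$. We replace the obstacles in the cores by the true ones if
\begin{equation}\label{gate}
(\xi_x,\sR\xi_x)\le\zeta^{-1/2}\big((\xi_x,\sM\xi_x)+z(x)^2\big)\qquad(x\in A^1).
\end{equation}
These cores are then no longer defective. Otherwise we refuse the repair. The test \eqref{gate} uses no unrevealed proposal.

\begin{lemma}\label{refuse}
Let $\zeta_n=\exp(-\log^2p_{n+1})$. If \eqref{gate} fails, then the cube of side $10L_n$ concentric with the $n$-block of the repair is $\zeta_n$-resonant for $Y$.
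\end{lemma}

\begin{proof}
Suppose that it is not. Take the connected components of the union of the covering balls that meet $B^*$, and let $\mathcal O$ be their part outside $A$. These components have diameter at most $p^{-3}$, by Lemma \ref{geometry}. So $G'$ has exactly the true obstacles in $\mathcal O$, and $V=0$ there.

Let $u$ be $G'_x$ minus a smooth local cutoff of $G_0(\cdot-x)$. It solves the equation of $G'$ with a source bounded in $L^2$. Put $j=\lceil|\log p|^4\rceil$. Choose a cutoff $\chi$, compactly supported in $\mathcal O$, that passes from $0$ to $1$ within distance $cj^{-2}$ of $A$. Then $\chi u$ is in the domain of the true $H$. Lemma \ref{remez} and the interior gradient estimate bound $u$ and $\nabla u$ in the transition layer. Non-resonance gives
\[
\|u\|_{L^2(\mathcal O)}\le\zeta_n^{-1}p^{-C}\big(1+\|u\|_{L^2(A)}+2^{-j}\|u\|_{L^2(\mathcal O)}\big).
\]
The last term can be absorbed. Since $\Psi\xi_x=G'_x-G_x$, we get
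\[
\|\Psi\xi_x\|_{L^2(S)}\le Z_1\big(\|\Psi\xi_x\|_w+z(x)\big).
\]

It remains to pass from $\Psi$ to $\Psi_{\rm in}$. The difference $(\Psi-\Psi_{\rm in})\xi$ is the Green function just after the first drain, applied to two sources. One is the change of $V$ times $\Psi\xi$. The other consists of the charges of $\Psi\xi$ at the obstacles inserted since. These obstacles are separated, so each charge is bounded by the $L^2$-norm of $\Psi\xi$ on a unit ball in $S$. By (A6),
\[
\|\Psi_{\rm in}\xi\|_{L^2(S)}\le Z_1\|\Psi\xi\|_{L^2(S)} .
\]
Moreover, \eqref{ward} gives $|(\Im\Psi_{\rm in}(x))\xi|\le s_{\rm in}(x)^{1/2}\|\Psi_{\rm in}\xi\|_{w_{\rm in}}$. With \eqref{dec1}, this gives $\|\Psi_{\rm in}\overline\xi\|_{L^2(S)}\le Z_1\|\Psi_{\rm in}\xi\|_{L^2(S)}$. Since $Z_1^7\le\zeta^{-1/2}$, \eqref{gate} holds.
\end{proof}

\begin{lemma}\label{insert}
After the accepted replacements and Lemma \ref{reset}, the state is admissible with $q=p^{1/50}$ and $\log Z\le\frac12|\log p|^3$. The parameter $\gamma$ has grown by $O(g^{1/4})$.
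\end{lemma}

\begin{proof}
The imaginary part of \eqref{krein} gives $(\xi_x,\sM\xi_x)\le\Pi(x)^{1/2}(\xi_x,\sN\xi_x)^{1/2}$. Together with \eqref{gate}, this yields
\[
|G'(x',x)-G(x',x)|\lesssim\Pi(x')^{1/2}\big(\Pi(x)^{1/2}+\zeta^{1/4}z(x)\big).
\]
By \eqref{flat} and \eqref{dec2}, (A6) holds with $Z=\zeta^{-2}$.

On $A$ we have $z\le Z_1$. By symmetry,
\[
|G'-G|\lesssim\phi\otimes\phi\ \mbox{ on }A\times A,\qquad\phi=\Pi^{1/2}+\zeta^{1/10}\Pi^{1/4}.
\]
Here $\phi^2\lesssim p^{0.009}$ and $\|\phi\|_2^2\lesssim k$, and $\phi$ is negligible beyond distance $p^{-3}$ from the cores. So (A2) is preserved, and the $L^4$-norm in (A3) grows by $O((kp^{0.027})^{1/4})$.

Since $G'-G$ has rank at most $k$, the trace norm argument of Step 6 shows that $D(f)$ changes by $O(k\int\phi^2(f-\bar v)^2dW)$. By Lemma \ref{energy}(1), this is $O(g)\cN_\omega(f,v)$. Likewise $(f,Kf)$ changes by $O(g)\int\omega f^2$. Sum over the groups, and apply Lemma \ref{reset} with $e_0\lesssim p^{0.009}$.
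\end{proof}

The levels decrease geometrically, so the increments of $\gamma$ sum to $o(1)$. The construction can therefore be continued through any given number of epochs, provided that $L$ is large.

\subsection{Proof of Lemma \ref{key}}

We first estimate the probability of a bad block. An $n$-block has at most $L_n^4$ trials in epoch $n$. Each fails with conditional probability at most $3p_n^{n_0}$. By successive conditioning, the probability that prescribed distinct blocks all satisfy (B1) is at most the product of the numbers $L_n^{-10M}$ for their levels.

Condition (B2) implies that the enlarged block is $\zeta_n$-resonant, or that it contains an $(n-1)$-block with more than $L_{n-1}^4$ points of $Y$. This event has probability at most $L_n^{-10M}$, by Proposition \ref{ids}(1), the regularity of $E=1$, and the Poisson tail. Such events are independent for disjoint enlarged blocks.

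Expand (B3) repeatedly. A bad $n$-block then yields a tree whose leaves satisfy (B1) or (B2). All descendants of a $j$-block lie within distance $20L_j$ of it, so the enlarged leaves are disjoint. The probability that a given tree occurs is at most the smaller of the products over its two kinds of leaves. It is therefore at most their geometric mean. Let $\pi_n$ be the supremum, over $n$-blocks, of the sum of these geometric means over all trees. Then
\[
\pi_0\le L_0^{-5M},\qquad\pi_n\le2L_n^{-5M}+(CL_n^3\pi_{n-1})^{5M}.
\]
Since $L_n=L_{n-1}^M$, induction gives $\pi_n\le L_n^{-4M}$.

Now stop after epoch $n-1$, at level $p_n$. Raise the level to $p_n+p_n^2$, and divide $\tau$ by $1+p_n$, so that $V$ is unchanged. Shift the heights of the unrevealed proposals up by $p_n^2$, and apply Lemma \ref{reset}. The heights below $p_n^2$ now carry no proposals. This does not affect layer trials above those heights, because \eqref{intensity} and (T0) use only upper bounds on the intensity. Perform stages down to the level $p=p_n^2$.

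All proposals have now been revealed, so $X=Y$ outside the defective set. A given unit cube meets that set with probability at most $C\pi_{n-1}+p_n^{n_0-1}\lesssim p_n^{20M}$. The number of points of $Y$ in the cube has a bounded second moment, and the cube contains at most $m$ points of $X\setminus Y$. The Schwarz inequality gives (iii). Statement (i) follows from (A1), Lemma \ref{geometry} and \eqref{tprime}. Statement (ii) follows from (A2), since $\Im G_0(x)=\sin|x|/4\pi|x|$ is bounded below for $|x|\le\sqrt3$. This proves Lemma \ref{key}. \qed

\section{Appendix}

\subsection{Clusters of obstacles}

The point of the next lemma is that it needs no lower bound on the distances between the obstacles.

\begin{lemma}\label{cluster}
For each $m$ there are constants $C$ and $D_m$ with the following property. Let $y_j$ be at most $m$ distinct points of $\R^3$, and let $\mathcal B$ be the union of the balls of radius $D_m$ about them. Put $\mathsf S=(\Im G_0(y_i-y_j))$. If $(\Delta+1)\phi=0$ in $\mathcal B$, then for all $\xi$
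\[
\Big|\sum_j\xi_j\phi(y_j)\Big|\le C\|\phi\|_{L^2(\mathcal B)}\,(\xi,\mathsf S\xi)^{1/2}.
\]
\end{lemma}

\begin{proof}
We have $(\xi,\mathsf S\xi)=(4\pi)^{-2}\int_{S^2}|\sum_j\xi_je^{i\theta\cdot y_j}|^2d\theta$. So for each Herglotz wave $\phi(x)=\int_{S^2}e^{i\theta\cdot x}f(\theta)d\theta$ with $f\in L^2(S^2)$, the inequality holds with a constant depending on $\phi$.

Suppose first that all points lie in a fixed closed ball of radius $b$. Let $\phi$ be an $L^2$-solution in the concentric ball of radius $b+1$. Fix a tuple $y^0$ in the smaller ball, possibly with coincident points. Consider the module, over the ring of holomorphic germs at $y^0\in\mathbf C^{3m}$, generated by the vectors $(\psi(y_j))_j$ with $\psi$ a Herglotz wave.

The partial sums of the spherical wave expansion of $\phi$ are Herglotz waves. By the interior analyticity estimates, they converge uniformly in a complex neighbourhood of the smaller ball. Cartan's closure theorem \cite[Chapter II.D]{GR} says that if holomorphic vector functions converge uniformly near a point and their germs belong to a given submodule, then so does the germ of the limit. Thus $(\phi(y_j))_j$ is a finite combination of the generators near $y^0$, with bounded coefficients.

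By compactness, $|\sum_j\xi_j\phi(y_j)|$ is bounded over all tuples and all $\xi$ with $(\xi,\mathsf S\xi)\le1$. The uniform boundedness principle makes this bound at most $C(m,b)\|\phi\|_{L^2}$.

For general positions, choose numbers $b_1<\dots<b_{m+1}$ with $b_{l+1}$ much larger than both $mb_l$ and $m\,C(m,mb_l)^2(mb_l+1)^3$. For some $l$, linking the points at distance $b_l$ and at distance $b_{l+1}$ gives the same partition. Between different parts, $\Im G_0$ is $O(1/b_{l+1})$. The first case, applied in both variables, shows that $\mathsf S$ is at least half of its block diagonal. Now sum the first case over the parts.
\end{proof}

\subsection{An estimate up to the boundary of the active set}

\begin{lemma}\label{remez}
Let $A$ be a union of closed unit lattice cubes, and let $B$ be the unit ball about $x\in A$. Suppose that $(\Delta+1+V)\psi=f$ in $B$, where $|V|\le1_A$. For every integer $j\ge1$, called the degree,
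\[
\sup_{|x'-x|\le cj^{-2}}|\psi(x')|\lesssim j^3\big(\|\psi\|_{L^2(A\cap B)}+\|f\|_{L^2(B)}\big)+2^{-j}\|\psi\|_{L^2(B)} .
\]
\end{lemma}

\begin{proof}
Subtract $G_0*(1_B(V\psi-f))$, which is uniformly bounded by a constant times the bracket. The rest solves the Helmholtz equation. On a fixed small ball about $x$, its Taylor polynomial of degree $j$ approximates it within $C4^{-j}$ times its norm in $L^2(B)$. That ball contains a cube of fixed size that lies in $A$ and contains $x$. Expansion in Legendre polynomials bounds the Taylor polynomial on the $cj^{-2}$-neighbourhood of this cube by $Cj^3$ times its $L^2$-norm on the cube.
\end{proof}

\subsection{Sparse families}

\begin{lemma}\label{geometry}
If a sparse family has diameters at most $b_*$, then
\[
d_*(x,x')\ge\tfrac12|x-x'|-Cb_*\log^4b_* .
\]
The family covers at most one tenth of any cube of side at least $b_*^{12/5}$.
\end{lemma}

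\begin{proof}
Add the classes $(\sqrt b,b]$ in increasing order. Suppose that the earlier classes give the lower bound $\theta|x-x'|-l$. Let $b'$ be the largest diameter in the new class. An arc contained in a ball of radius $b^{6/5}$ meets at most $\log^2b$ new balls, and we may shorten it so that it visits each only once. Its length outside the balls is thus at least $\theta$ times its displacement minus
\[
l'=(1+\log^2b)(b'+l).
\]
Cut an arbitrary path into such arcs, all but the last of displacement $b^{6/5}$. We obtain the lower bound $(\theta-l'b^{-6/5})|x-x'|-l'$.

By induction $l'\le4b\log^2b$. In particular $l\lesssim\sqrt b\log^2b$, and so $l'\lesssim b'\log^4b'$. The losses $l'b^{-6/5}$ sum to less than $1/2$, since all diameters are large. Finally, one class covers a fraction $O(b^{-3/5}\log^2b)$ of the cube, and these fractions sum to less than $1/10$.
\end{proof}

\subsection{Martingale inequalities}

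Let $\mathcal M$ be a real martingale starting at $0$, with jumps at most $b$ in modulus and predictable quadratic variation at most $v$. Freedman's inequality \cite{Fr} states that
\begin{equation}\label{freedman}
\P(\sup|\mathcal M|\ge x)\le2\exp\Big(-\frac{x^2}{2(v+bx)}\Big).
\end{equation}
Let $\mathcal M=\sum d_j$ be a martingale of self-adjoint operators, and put $\|\cdot\|_{(l)}=(\E\tr|\cdot|^l)^{1/l}$ for $l\ge2$. The inequality of Junge and Xu \cite{JX} states that
\begin{equation}\label{jx}
\|\mathcal M\|_{(l)}\le C_l\Big\{\Big\|\Big(\sum\E_{j-1}[d_j^2]\Big)^{1/2}\Big\|_{(l)}+\Big(\sum\|d_j\|_{(l)}^l\Big)^{1/l}\Big\}.
\end{equation}
Both extend to stopped compensated jump processes of bounded intensity by discretizing time.

\end{document}
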